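# Löwner's theorem in several variables without convexity, and the McCarthy Champagne conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pálfia's several-variable Löwner theorem equates monotonicity, a resolvent formula and analytic continuation for free functions on the positive cone. Later work extended it to convex free domains. We prove it on two kinds of nonconvex domains: star-shaped free domains in any number of variables, and commuting pairs with spectrum in a star-shaped open set. We then show that it fails for commuting triples, even for rational functions on the positive orthant. In particular, the McCarthy Champagne conjecture is true in two variables and false in three or more.

## 1. Introduction

Tuples of Hermitian matrices are ordered coordinatewise. Write $\Pi$ for the upper half-plane, and $\Pi_n^k$ for the $k$-tuples of $n\times n$ matrices with $\operatorname{Im}Z_i>0$. A function on tuples of matrices is *free* if it preserves sizes and respects direct sums and unitary conjugation.

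### Previous results

Pálfia [P1] considered positive free functions on $k$-tuples of positive invertible operators. He proved that monotonicity, concavity, a Schur complement formula, and analytic continuation to the upper half-space are equivalent.

Pascoe and Tully-Doyle [PT1, Pa1, PT2] proved the equivalence of monotonicity and continuation on all *convex* free domains, also over operator systems. They obtained a resolvent formula near a scalar point. On nonconvex free domains, their results characterize *local* monotonicity [PT1, Theorem 4.19].

The basic nonconvex domain is the set of commuting tuples with joint spectrum in an open set $E\subset\mathbb R^k$. Agler, McCarthy and Young [AMY], with a refinement by Pascoe [Pa2], showed that $f:E\to\mathbb R$ is locally monotone there exactly when it continues to a *Pick–Agler function*. This means a holomorphic function on $\Pi^k$ satisfying
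$$f(z)-\overline{f(w)}=\sum_i(z_i-\bar w_i)K_i(z,w)$$
with positive semidefinite kernels $K_i$.

Ordered commuting tuples need not be joined by an increasing path of commuting tuples, so monotonicity does not follow. It was proved in [AMY, Theorem 9.6] for rational functions of two variables on rectangles, and the authors asked about rational functions of more variables. The *McCarthy Champagne conjecture* asserts that local monotonicity implies monotonicity whenever $E$ is convex. Bickel, Pascoe and Tully-Doyle [BPT] proved it for two-variable quasi-rational functions and for perspective functions.

Finally, Pálfia [P2] showed that a positive function on $(0,\infty)^k$ is monotone on commuting tuples exactly when it is the scalar restriction of one of the free functions of [P1].

### New results

We consider two types of domain $D=\bigsqcup_nD_n$. In both, a translation has put the centre at $0$.

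**Type I.** The set $D$ consists of Hermitian $k$-tuples, contains the scalar point $0$, and is closed under direct sums and unitary conjugation. It is *star-shaped*: $tX\in D$ for $X\in D$ and $0\le t\le1$. It is *uniformly open*: for each $X\in D$ there is $\varepsilon>0$ such that $D$ contains the Hermitian $\varepsilon$-ball about $I_m\otimes X$ for every $m$. The function $f$ is any Hermitian-valued free function on $D$.

**Type II.** Here $k=2$, and $D$ consists of the commuting Hermitian pairs with joint spectrum in an open set $E\subset\mathbb R^2$ that is star-shaped about $0$. The function $f:E\to\mathbb R$ is arbitrary, and acts on $D$ by the functional calculus.

A *realization* consists of a Hilbert space $\mathcal H$, a bounded self-adjoint operator $A$, orthogonal projections $P_1,\dots,P_k$ with sum $I$, a vector $v\in\mathcal H$, and $c\in\mathbb R$. Put $Z_P=\sum_i P_i\otimes Z_i$, and abbreviate $A\otimes I$ and $v\otimes I$ to $A$ and $v$. The realization is *regular at $Z$* if $I-AZ_P$ is invertible. In that case put
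$$\Phi(Z)=cI+v^*Z_P(I-AZ_P)^{-1}v.\tag{1}$$

**Theorem 1.** *For $(D,f)$ of either type, the following are equivalent.*

* **(M)** *$f$ is monotone: $f(X)\le f(Y)$ whenever $X\le Y$ in $D$.*
* **(L)** *$f$ is locally monotone: $f(\gamma(0))\le f(\gamma(1))$ for every $C^1$ path $\gamma$ in $D$ with $\gamma'\ge0$.*
* **(R)** *$f=\Phi$ on $D$ for a single realization that is regular at every point of $D$.*
* **(P)** *In Type I, for each $n$, $f$ extends continuously to $D_n\cup\Pi_n^k$, and the extension is holomorphic with $\operatorname{Im}f\ge0$ on $\Pi_n^k$. In Type II, the same is required only for $n=1$, that is, on $E\cup\Pi^2$.*

What is new is that (L) or (P) implies (R) and (M), although $D$ is not convex. Remark 5 explains how the theorem contains Pálfia's.

For a Type I example, take $f(X)=X_2(I-X_1X_2)^{-1}$ on the set where $X_1X_2$ has no eigenvalue in $[1,\infty)$. It has the form (1) with $A=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, so it is monotone. It has no continuous extension to a convex domain.

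The restriction $k=2$ in Type II is sharp.

**Theorem 2.** *For every $k\ge3$ there is a real rational function $g$, positive and analytic on $(0,\infty)^k$, with the following properties. It is locally monotone on commuting positive definite tuples and continues to a Pick–Agler function. Yet $g(S)\not\le g(T)$ for some commuting positive definite tuples $S\le T$.*

Together these theorems settle the Champagne conjecture in every dimension. Theorem 2 also answers the above question of [AMY] negatively. Its proof finds $g$ within an explicit family, but does not exhibit $S$ and $T$.

**Corollary 3.** *A function $g:(0,\infty)^2\to(0,\infty)$ is the scalar restriction of a monotone free function on positive definite pairs if and only if it continues to a holomorphic map $\Pi^2\to\overline\Pi$. In three or more variables, even a Pick–Agler continuation does not suffice.*

## 2. Preliminaries

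We use the following published results.

**(K1)** [Pa1, Theorem 1.2; PT2, Theorem 5.1]. Let $R_1,R_2$ be finite-dimensional real operator systems. A monotone free function from a convex free domain over $R_1$ to the Hermitian matrices over $R_2$ is real analytic and continues analytically to $\{\operatorname{Im}Z>0\}$. (These papers also require invariance under similarities between Hermitian points. This follows from unitary invariance by polar decomposition.)

**(K2)** [PT2, Theorems 3.4 and 4.2]. A monotone free function on a ball $\{\max_i\|X_i\|<\varepsilon\}$ has the form (1) on a smaller ball.

**(K3)** [AMY, §8; Pa2]. Let $E\subset\mathbb R^k$ be open. A function $f:E\to\mathbb R$ is locally monotone on commuting tuples if and only if it is analytic and continues to a Pick–Agler function. This holds if $f$ is $C^1$ and there are positive semidefinite kernels $K_i$ on $E$ with $K_i(x,x)=\partial_if(x)$ and $f(x)-f(x')=\sum_i(x_i-x_i')K_i(x,x')$.

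**(K4)** [Ag]. For every holomorphic $\varphi:\mathbb D^2\to\overline{\mathbb D}$ there are holomorphic maps $a_1,a_2$ into separable Hilbert spaces with
$$1-\varphi(\zeta)\overline{\varphi(\zeta')}=\sum_{i=1}^2(1-\zeta_i\bar\zeta_i')\langle a_i(\zeta),a_i(\zeta')\rangle .$$

We also use standard one-variable operator theory [SF], and the following elementary block inequality.

**(B)** If a bounded self-adjoint $2\times2$ block operator $S$ has $S_{11}\le X$, and $\varepsilon>0$, then $S\le(X+\varepsilon I)\oplus CI$ for all large $C$.

Fix a bounded self-adjoint $A$. For an operator $Y$ with $I-AY$ invertible, put
$$R(Y)=Y(I-AY)^{-1},\qquad Q(Y)=(I-AY)^{-1}A=A+AR(Y)A .$$
Then $R(Y^*)=R(Y)^*$ and $Q(Y^*)=Q(Y)^*$. If $\operatorname{Im}Y\ge\varepsilon I>0$, then $I-AY=(Y^{-1}-A)Y$ is invertible, and both $R(Y)=(Y^{-1}-A)^{-1}$ and $Q(Y)$ have nonnegative imaginary part. Hence **(R) implies (P)**.

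Direct multiplication gives
$$I-AY=(I-AX)\bigl(I-Q(X)(Y-X)\bigr),\tag{2}$$
$$R(Y)-R(X)=(I-XA)^{-1}(Y-X)\bigl(I-Q(X)(Y-X)\bigr)^{-1}(I-AX)^{-1}.\tag{3}$$

**Lemma 4.** *Let $X\le Y$ be bounded self-adjoint operators. If $I-tAX$ and $I-tAY$ are invertible for all $t\in[0,1]$, then $R(X)\le R(Y)$.*

*Proof.* Put $\Delta=(Y-X)^{1/2}$. By (2), $I-tQ(tX)\Delta^2$ is invertible. Hence so is the self-adjoint operator $M_t=I-t\Delta Q(tX)\Delta$. The path $M_t$ is norm continuous and starts at $I$, so $M_1>0$. By (3),
$$R(Y)-R(X)=(I-XA)^{-1}\Delta M_1^{-1}\Delta(I-AX)^{-1}\ge0.\qquad\square$$

Both types of domain are star-shaped, so Lemma 4 applied to $X_P\le Y_P$ shows that **(R) implies (M)**. Clearly **(M) implies (L)**. It remains to deduce (R) from each of (L) and (P).

## 3. Proof of Theorem 1 for Type I

Each of (L) and (P) implies
$$f(X)\le f(Y)\quad\text{if }X\le Y\text{ and the segment }[X,Y]\text{ lies in }D.\tag{4}$$
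For (L) this is immediate. Assume (P), and suppose first that $H=Y-X>0$. For each vector $\xi$, the function $z\mapsto\langle f(X+zH)\xi,\xi\rangle$ maps $\Pi$ to $\overline\Pi$ and has continuous real boundary values near $[0,1]$. It is therefore nondecreasing on $[0,1]$. The case $H\ge0$ follows by continuity.

We now deduce (R) from (4).

**Step 1: one formula continues $f$ from every point.** By (K2), $f=\Phi$ near $0$ for some realization. The closed span of the vectors
$$w=P_{i_m}A\cdots AP_{i_2}AP_{i_1}v,\qquad m\ge1,\tag{5}$$
contains $v$ and is invariant under $A$ and all $P_i$. Restricting to it, we may assume that it equals $\mathcal H$.

For $X\in D_n$, apply (K1) to $H\mapsto f(I_m\otimes X+H)$ on the ball $\|H\|<\varepsilon$. Here $R_2$ is the space of Hermitian $n\times n$ matrices and $R_1=R_2^k$. Thus $f$ has a holomorphic germ at $X$, and this germ continues to a holomorphic function $F_X$ on $\Pi_n^k$.

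By the identity theorem, $X\mapsto F_X$ is locally constant. Since $D_n$ is connected, $F_X=F_0=\Phi$. Taking adjoints, we see that near every point of $D_n$ the germ of $f$ agrees with $\Phi$ on both $\Pi_n^k$ and $-\Pi_n^k$.

**Step 2: matrix coefficients of the resolvent continue.** Fix $X\in D_n$, and write $X+z=(X_i+zI)_i$. Choose an open interval $J\ni0$ with $X+t\in D$ for $t\in J$. For nonreal $z$ put $q(z)=Q((X+z)_P)$.

Fix $w$ as in (5). Consider the tuple with $2m+1$ diagonal blocks of size $n$,
$$Z(z)=0\oplus\cdots\oplus0\oplus(X+z)\oplus0\oplus\cdots\oplus0,$$
where $X+z$ is in the middle. Define a tuple $N$ as follows. The block $(j,j+1)$ of $N_i$ is $I_n$ if $i$ is the $j$th letter of $i_1\dots i_mi_m\dots i_1$. All other blocks are zero.

Expand (3) as a finite geometric series, using $Q(0)=A$. The block $(1,2m+1)$ of $\Phi(Z(z)+sN)$ is then
$$s^{2m}\,w^*q(z)w.$$

Let $t\in J$, so that $Z(t)\in D$. Take nonreal $z$ near $t$. Both $\Phi$ and the germ of $f$ at $Z(t)$ are holomorphic near $Z(z)$. They agree there by Step 1, since $Z(z)$ lies in the closure of the upper or lower half-space. Taking the coefficient of $s^{2m}$ shows that $w^*q(z)w$ extends holomorphically across $t$. Thus it extends across all of $J$, an interval that does not depend on $w$.

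**Step 3: regularity.** The operator-valued Nevanlinna formula gives
$$q(z)=C_0+C_1z+\int_{\mathbb R}\frac{1+tz}{t-z}\,d\Sigma(t),$$
where $\Sigma$ is a bounded positive operator measure. By Step 2 and Stieltjes inversion, the positive operator $\Sigma(J)$ annihilates every vector $w\otimes\xi$. These vectors span a dense subspace, so $\Sigma(J)=0$.

Therefore
$$(I-A(X+z)_P)^{-1}=I+q(z)(X+z)_P$$
stays bounded as $z\to0$. Hence $I-AX_P$ is invertible, and $f(X)=\Phi(X)$ by Step 1 and continuity. $\square$

**Remark 5 (recovering Pálfia's theorem).** Let $F$ be a positive monotone free function on positive invertible tuples on all Hilbert spaces. Apply Theorem 1 to $F(I+X)$ on the matrix domain $\{X_i>-I\}$.

Since $I-tA$ is invertible for all $t>-1$, we have $A=-B^2$ with $0\le B\le I$. Put $Y=(X-I)_P$. On matrices, $F(X)$ is then the Schur complement $G(X)$ of the lower right block in
$$\begin{pmatrix}c+v^*Yv&v^*YB\\ BYv&I+BYB\end{pmatrix}.$$
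This pencil has positive semidefinite linear coefficients. It is positive at $X=\varepsilon I$ for every $\varepsilon>0$, so its constant term is also positive semidefinite. This is Pálfia's formula, with a one-dimensional pivot space and a vector state.

The formula holds for operators too. Indeed, $G$ is strongly continuous on the sets $\{\varepsilon I\le X_i\le CI\}$. Let $e$ be a finite-rank projection. Apply (B) to $X$ and to $X^{-1}$, use monotonicity of $F$, and let $\varepsilon\to0$. This gives
$$eG\bigl((eX^{-1}e+e^\perp)^{-1}\bigr)e\le eF(X)e\le eG(eXe+e^\perp)e .$$
Letting $e\uparrow I$ gives $F=G$. In particular, the semicontinuity assumption made in [P1] for nonseparable spaces is unnecessary. Concavity and continuation follow from the formula, and the converse implications in [P1] are elementary.

## 4. Proof of Theorem 1 for Type II

By (K3), (L) implies (P). For a commuting Hermitian pair $X$, the operator $X_P$ is a direct sum of the operators $x_P$, where $x$ runs over the joint eigenvalues. So the next theorem shows that (P) implies (R).

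**Theorem 6.** *Let $E\subset\mathbb R^2$ be any open set containing $0$. Let $f:E\cup\Pi^2\to\overline\Pi$ be continuous, holomorphic on $\Pi^2$, and real on $E$. Then $f=\Phi$ on $E\cup\Pi^2$ for a realization that is regular at every point of $E$.*

Step 1 below is an infinite-dimensional form of Kummert's construction; see [Kn]. Restrictions to boundary slices were used for inner functions in [BK, BPT].

*Proof.* Put
$$\zeta_j=\frac{1+iz_j}{1-iz_j},\qquad \varphi(\zeta)=\frac{f(z)-i}{f(z)+i},$$
and write $\zeta=(\lambda,\mu)$. The set $E$ corresponds to an open set $\Omega\subset\mathbb T^2$ containing $(1,1)$. The function $\varphi$ is continuous on $\mathbb D^2\cup\Omega$, bounded by $1$, unimodular on $\Omega$, and nowhere equal to $1$.

**Step 1: choosing the model.** Let $a=a_1$ be as in (K4). Then $\|a(\lambda,\mu)\|^2\le(1-|\lambda|^2)^{-1}$. Using (K4) at points with the same second coordinate gives
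$$\Bigl\|\sum_jc_j\bigl(\varphi(\lambda_j,\mu),a(\lambda_j,\mu)\bigr)\Bigr\|\le\Bigl\|\sum_jc_j\bigl(1,\lambda_ja(\lambda_j,\mu)\bigr)\Bigr\|\tag{6}$$
for all finite families of scalars $c_j$ and points $\lambda_j\in\mathbb D$.

In the vector-valued Hardy space in the variable $\mu$, let $\mathcal M$ be the closed span of the functions $\mu^ja(\lambda,\cdot)$, for $j\ge0$ and $\lambda\in\mathbb D$. By the Wold decomposition, there is a unitary from $\mathcal M$ onto some $H^2(\mathcal H_1)$ that intertwines the shifts. Let $u(\lambda,\cdot)$ be the image of $a(\lambda,\cdot)$, and put $\mathcal E=\mathbb C\oplus\mathcal H_1$.

The functions $\mu^j(1,\lambda u(\lambda,\cdot))$ span a dense subspace of $H^2(\mathcal E)$. Indeed, $\lambda=0$ gives the first summand. Subtracting then gives $\mu^ju(\lambda,\cdot)$ for $\lambda\ne0$, and weak continuity in $\lambda$ gives it for $\lambda=0$.

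Take the $c_j$ in (6) to be polynomials in $\mu$, and integrate over circles. It follows that
$$\mu^j(1,\lambda u(\lambda,\cdot))\longmapsto\mu^j(\varphi(\lambda,\cdot),u(\lambda,\cdot))$$
extends to a contraction on $H^2(\mathcal E)$ that commutes with the shift. It is therefore multiplication by a contractive holomorphic function $\Theta:\mathbb D\to B(\mathcal E)$, and
$$\Theta(\mu)\bigl(1,\lambda u(\lambda,\mu)\bigr)=\bigl(\varphi(\lambda,\mu),u(\lambda,\mu)\bigr).\tag{7}$$

The strong radial limit $\Theta(\omega)$ exists for almost every $\omega\in\mathbb T$. Since $u=(I-\lambda\Theta_{22})^{-1}\Theta_{21}$, for these $\omega$ the radial limits $u(\lambda,\omega)$ and $\varphi(\lambda,\omega)$ exist for all $\lambda\in\mathbb D$ and satisfy (7). Moreover,
$$\overline{\operatorname{span}}\{u(\lambda,\omega):\lambda\in\mathbb D\}=\mathcal H_1\quad\text{for almost every }\omega.\tag{8}$$
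To see this, take a countable dense set of constant functions in $H^2(\mathcal H_1)$. Approximate each by combinations of the functions $\mu^ju(\lambda,\cdot)$, and pass to almost everywhere convergent subsequences.

Choose a unitary $V$ on a space $\mathcal E\oplus\mathcal H_2$ with
$$\Theta(\mu)=V_{11}+\mu V_{12}(I-\mu V_{22})^{-1}V_{21}.$$
Restrict $V$ to the smallest reducing subspace containing $\mathcal E$. This does not change $\Theta$, and now no nonzero subspace of $\mathcal H_2$ reduces $V$.

Fix $(\alpha,\beta)\in\Omega$. Put $Z=1\oplus\alpha I$ on $\mathcal E$ and $\Lambda=Z\oplus\beta I$ on $\mathcal E\oplus\mathcal H_2$. Steps 2 and 3 prove that
$$I-V\Lambda\text{ is invertible.}\tag{9}$$

**Step 2: a common spectral gap on slices.** For a contraction $T$ and $s\in\mathbb D$, put
$$\mathcal P(s,T)=2\operatorname{Re}(I-sT)^{-1}-I\ge0.$$
Its mean over each circle $|s|=\rho$ is $I$. For unitary $T$, it is the Poisson integral at $\bar s$ of the spectral measure of $T$.

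Choose an open arc $J$ centred at $1$ such that $(s\alpha,\omega)\in\Omega$ and $s\varphi(s\alpha,\omega)\ne1$ for all $s\in J$ and $\omega\in\beta J$. Put $T_\omega=\Theta(\omega)Z$. We claim that, for almost every $\omega\in\beta J$, the operator $T_\omega$ is unitary and has no spectrum in $J$.

Fix $\omega\in\beta J$ satisfying (7) and (8). Write $T=T_\omega$ and $e=(1,0)\in\mathcal E$. By (7),
$$(I-sT)^{-1}e=\frac{(1,\,su(s\alpha,\omega))}{1-s\varphi(s\alpha,\omega)}.$$
So $e$ is cyclic for $T$, by (8). Also
$$\langle\mathcal P(s,T)e,e\rangle=\operatorname{Re}\frac{1+s\varphi(s\alpha,\omega)}{1-s\varphi(s\alpha,\omega)}.$$
By continuity of $\varphi$ on $\mathbb D^2\cup\Omega$, this tends to $0$ as $s$ tends to any point of $J$.

Let $U$ be the standard unitary dilation of $T$ on $\mathcal D_-\oplus\mathcal E\oplus\mathcal D_+$. For $j\ge0$ it satisfies $U^j\mathcal E\subset\mathcal E\oplus\mathcal D_+$ and $U^{-j}\mathcal E\subset\mathcal D_-\oplus\mathcal E$. By the last paragraph, the spectral measure of $U$ at $e$ vanishes on $J$.

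By Runge's theorem, $\bar z$ is a uniform limit of polynomials in $z$ on $\mathbb T\setminus J$. Hence the closed spans of $\{U^je\}_{j\ge0}$ and $\{U^{-j}e\}_{j\ge0}$ coincide. This common subspace reduces $U$ and lies in $\mathcal E$, so $T=U$ on it. Since $e$ is cyclic for $T$, it is all of $\mathcal E$. This proves the claim.

**Step 3: the gap passes to $V\Lambda$.** A Schur complement computation shows that the compression of $(I-sV\Lambda)^{-1}$ to $\mathcal E$ is $(I-s\Theta(s\beta)Z)^{-1}$. For fixed $s\in\mathbb D$, the function $\mu\mapsto(I-s\Theta(\mu)Z)^{-1}$ is bounded and holomorphic. With $m$ denoting normalized arc length, Poisson's formula gives
$$P_{\mathcal E}\,\mathcal P(s,V\Lambda)|_{\mathcal E}=\int_{\mathbb T}\frac{1-|s|^2}{|\omega-s\beta|^2}\,\mathcal P(s,T_\omega)\,dm(\omega).\tag{10}$$

Let $J_0$ be an open arc centred at $1$ with closure in $J$. Put $s=\rho\theta$ and integrate (10) over $\theta\in J_0$. We split the integral in $\omega$ into two parts.

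* For almost every $\omega\in\beta J$, Step 2 gives $\mathcal P(s,T_\omega)\le C(1-\rho)I$, with $C$ depending only on $J$ and $J_0$. The scalar kernel has integral at most $1$ in $\omega$.
* For $\omega\notin\beta J$, the scalar kernel is at most $C(1-\rho)$. The integral of $\mathcal P(\rho\theta,T_\omega)$ in $\theta$ is at most $I$.

The total is at most $2C(1-\rho)I$. Let $\rho\to1$. By Fatou's lemma, the spectral subspace $\mathcal N$ of $V\Lambda$ for $J_0$ is orthogonal to $\mathcal E$.

Thus $\mathcal N\subset\mathcal H_2$, where $\Lambda$ is scalar. So $V\mathcal N=V\Lambda\mathcal N=\mathcal N$, and $\mathcal N$ reduces $V$. Therefore $\mathcal N=0$, which proves (9).

**Step 4: return to the half-plane.** Let $\mathcal H=\mathcal H_1\oplus\mathcal H_2$, with coordinate projections $P_1,P_2$. By (9) at $(1,1)$, the operator
$$\mathbf A=i(I+V)(I-V)^{-1}=\begin{pmatrix}c&v^*\\v&A\end{pmatrix}$$
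is bounded and self-adjoint on $\mathbb C\oplus\mathcal H$. Its blocks define our realization.

Put $\mathbf u=\bigl(u,\,(I-\mu V_{22})^{-1}V_{21}(1,\lambda u)\bigr)\in\mathcal H$. Then (7) gives $V(1,\zeta_P\mathbf u)=(\varphi,\mathbf u)$. Put $h=i(\zeta_P+I)\mathbf u/(1-\varphi)$. Since $\zeta_j-1=iz_j(\zeta_j+1)$, we obtain
$$\mathbf A(1,z_Ph)=(f(z),h).$$
Thus $h=(I-Az_P)^{-1}v$ and $f(z)=\Phi(z)$ for $z\in\Pi^2$.

Finally, let $x\in E$ correspond to $(\alpha,\beta)$, and put $\mathbf x=0\oplus x_P$. Then
$$(\mathbf A+iI)(I-V\Lambda)(I-i\mathbf x)=2i(I-\mathbf A\mathbf x)=2i\begin{pmatrix}1&-v^*x_P\\0&I-Ax_P\end{pmatrix}.$$
By (9), $I-Ax_P$ is invertible. By continuity, $f(x)=\Phi(x)$. $\square$

This completes the proof of Theorem 1.

## 5. Failure in three commuting variables

We first show that monotonicity on an orthant is equivalent to representation by a positive pencil. We then construct rational functions that have definite pencils but converge to a function that has none. Moving the generators of a cone one at a time will produce the counterexample.

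### 5.1. Positive pencils

The next lemma is essentially known [P2, KV]. We include a proof.

**Lemma 7.** *A continuous $g:(0,\infty)^k\to(0,\infty)$ is monotone on commuting tuples if and only if*
$$1/g(s)=\Bigl\langle\Bigl(B_0+\sum_{i=1}^ks_iB_i\Bigr)^{-1}v,v\Bigr\rangle\tag{11}$$
*for a vector $v$ and operators $B_i\ge0$ with $\sum_{i=0}^kB_i=I$. In that case $g$ is the restriction of a monotone free function.*

*Proof.* Given (11), the free function $\bigl(v^*(B_0\otimes I+\sum_i B_i\otimes X_i)^{-1}v\bigr)^{-1}$ is monotone and agrees with $g$ on commuting tuples.

Conversely, let $g$ be monotone. Take points $s^1,\dots,s^n$. Put $X_i=\operatorname{diag}(s_i^1,\dots,s_i^n)$ for $1\le i\le k$, and $X_0=I$. We claim that, for any matrix $W$,
$$W^*X_iW\le X_i\ \ (0\le i\le k)\quad\Longrightarrow\quad W^*g(X)W\le g(X).\tag{12}$$

The case $i=0$ says that $W$ is a contraction, so it is the upper left block of a unitary $U$. The commuting matrices $S_i=U^*(X_i\oplus\varepsilon I)U$ have upper left blocks at most $X_i+\varepsilon I$. By (B), $S_i\le(X_i+2\varepsilon I)\oplus CI$ for large $C$. Apply $g$ and compare upper left blocks. Since $g>0$, this gives $W^*g(X)W\le g(X+2\varepsilon)$. Letting $\varepsilon\to0$ proves (12).

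Next suppose that a matrix $C$ satisfies $\operatorname{Re}(CX_i)\ge0$ for $0\le i\le k$. Then $I+C$ is invertible. Put $W=(I-C^*)(I+C^*)^{-1}$. For Hermitian $Y$,
$$(I+C)(Y-W^*YW)(I+C^*)=4\operatorname{Re}(CY).$$
So (12) gives $\operatorname{Re}(Cg(X))\ge0$.

Let $\mathbf J$ be the all-ones matrix. The cone $\{\sum_{i=0}^kX_iK_i:K_i\ge0\}$ is closed, since the trace of the sum bounds each $K_i$. By the last paragraph, every functional $\operatorname{Re}\operatorname{tr}(C\,\cdot)$ that is nonnegative on this cone is nonnegative at $g(X)\mathbf J$. Hence $g(X)\mathbf J$ belongs to the cone. With $s_0=1$, this says that
$$\sum_{i=0}^ks_iK_i(s,s')=g(s)\tag{13}$$
for all $s,s'$ in our finite set. Since $K_i(s,s)\le g(s)/s_i$, Tychonoff's theorem gives positive semidefinite kernels satisfying (13) on the whole orthant.

Write $K_i(s,s')=\langle u_i(s),u_i(s')\rangle$ and $u=\bigoplus_i u_i$. Let $\mathcal H$ be the closed span of the vectors $u(s)$. Let $B_i$ be the compression to $\mathcal H$ of the $i$th coordinate projection. Then (13) reads $\langle\sum_is_iB_iu(s),u(s')\rangle=g(s)$.

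In particular, $v=u(\mathbf 1)/g(\mathbf 1)$ satisfies $\langle v,u(s')\rangle=1$ for all $s'$. Hence $\sum_is_iB_iu(s)=g(s)v$. Solving for $u(s)$ and pairing with $v$ gives (11). $\square$

Write points of $\mathbb R^4$ as $(t,y)$ with $y\in\mathbb R^3$, and put
$$r=|y|,\qquad \Gamma=\{(t,y):t>4r\}.$$
Let $h$ be a real rational function on $\mathbb R^4$, homogeneous of degree $-1$, that is positive and has no poles on $\Gamma$.

Call a basis $e_0,\dots,e_3$ of $\mathbb R^4$ contained in $\Gamma$ *good for $h$* if the following holds. There are a linear map $L$ from $\mathbb R^4$ to bounded self-adjoint operators, and a vector $v$, such that
$$L(e_i)\ge0,\qquad L(e_0+\dots+e_3)=I,\qquad h(x)=\langle L(x)^{-1}v,v\rangle$$
for all $x$ in the open cone spanned by the basis. Goodness does not depend on the order of the basis.

The *chart* of an ordered basis is the function
$$g(s)=1/h(e_0+s_1e_1+s_2e_2+s_3e_3),\qquad s\in(0,\infty)^3.$$
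By Lemma 7 and homogeneity, **a basis is good if and only if its chart is monotone on commuting triples.**

**Lemma 8.** *If $(e_0',e_1,e_2,e_3)$ is good, then the chart of every basis $(e_0,e_1,e_2,e_3)$ in $\Gamma$ is locally monotone and continues to a Pick–Agler function.*

*Proof.* Take $L$ and $v$ from the good basis, and let $e$ be the sum of its vectors. Fix $x\in\Gamma$. The identity
$$h(x+ze)=\langle(L(x)+z)^{-1}v,v\rangle$$
holds for large positive $z$, and hence for all nonreal $z$.

Let $\nu$ be the spectral measure of $L(x)$ at $v$. Put $z=i\varepsilon$, take imaginary parts, divide by $-\varepsilon$, and let $\varepsilon\downarrow0$. This gives
$$\int\lambda^{-2}\,d\nu(\lambda)=-\partial_eh(x)<\infty .$$
So the equation $L(x)u=v$ is solvable. Its unique solution $u(x)$ of least norm satisfies
$$\|u(x)\|^2=-\partial_eh(x),\qquad\langle u(x),v\rangle=h(x).$$

The map $u$ is continuous on $\Gamma$. Indeed, if $x_n\to x$, then $\|u(x_n)\|\to\|u(x)\|$. Every weak cluster point of $u(x_n)$ solves $L(x)u=v$ and has norm at most $\|u(x)\|$, so it equals $u(x)$. Hence $u(x_n)\to u(x)$ in norm.

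Self-adjointness gives $h(x')-h(x)=\langle L(x-x')u(x),u(x')\rangle$. For $i=1,2,3$, put
$$u_i(s)=g(s)L(e_i)^{1/2}u\Bigl(e_0+\sum_js_je_j\Bigr).$$
Then $g(s)-g(s')=\sum_i(s_i-s_i')\langle u_i(s),u_i(s')\rangle$. By continuity, $\partial_ig=\|u_i\|^2$. Now apply (K3). $\square$

### 5.2. An explicit family

Put
$$\xi_1=y_3^3,\qquad\xi_2=y_1^2y_2,\qquad\eta=y_1y_2y_3^2,\qquad\sigma=\xi_1^2+\xi_2^2,\qquad\tau=\xi_1\eta .$$
Define three sequences by the following table.

| $\nu$ | $-4$ | $-3$ | $-2$ | $-1$ | $0$ | $1$ | $2$ | $3$ | $4$ |
|---|---|---|---|---|---|---|---|---|---|
| $\chi_\nu$ | 0 | 0 | 1 | 0 | 1 | 0 | 1 | 0 | 0 |
| $a_\nu$ | 1 | 1 | −26 | 79 | −110 | 79 | −26 | 1 | 1 |
| $b_\nu$ | −1 | 6 | −14 | 14 | 0 | −14 | 14 | −6 | 1 |

Direct calculation gives:

* $\sum_\nu a_\nu\nu^j=0$ unless $j$ is even and $j\ge6$, and $\sum_\nu a_\nu\nu^6=6480$;
* $\sum_\nu b_\nu\nu^j=0$ unless $j$ is odd and $j\ge7$, and $\sum_\nu b_\nu\nu^7=10080$.

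For parameters $M,\delta>0$ and $\kappa\ge0$, and for $y\ne0$, put
$$w_\nu(y)=M\chi_\nu+\kappa+a_\nu\frac{\sigma}{r^6}+\delta b_\nu\frac{\tau}{r^7},\qquad h_\kappa(t,y)=\sum_{\nu=-4}^4\frac{w_\nu(y)}{t-\nu r}.$$
For a polynomial $\psi(t,y)$, write $\ell(\psi)=\sum_\nu w_\nu(y)\psi(\nu r,y)$. By the identities above, $m_j=\ell(t^j)$ belongs to $\mathcal R_j$, the space of real forms of degree $j$ in $y$. For large $t$ we have $h_\kappa=\sum_jm_jt^{-j-1}$.

Put
$$q=t\prod_{\nu=1}^4(t^2-\nu^2r^2),\qquad p=t^3-4r^2t .$$
Then $qh_\kappa$ is a polynomial in $t$ whose coefficients are polynomials in $y$. So $h_\kappa$ is rational, homogeneous of degree $-1$, and has no poles on $\Gamma$.

For operators $A_1,A_2,A_3$, write $A(y)=\sum_i y_iA_i$.

**Lemma 9.** *For $\kappa=0$, there are no bounded self-adjoint $A_1,A_2,A_3$ and vector $v$ with $m_j(y)=\langle A(y)^jv,v\rangle$ for all $j$.*

*Proof.* Suppose there are. Consider the vector-valued cubic form $\omega(y)=p(A(y),y)v$. Since $p(\nu r,y)=0$ whenever $\chi_\nu\ne0$, we have
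$$\|\omega(y)\|^2=\ell(p^2)=6480\,\sigma,\qquad\langle A(y)\omega(y),\omega(y)\rangle=\ell(tp^2)=10080\,\delta\tau .$$

We use the standard Newton polytope argument. If $\alpha$ is a vertex of the Newton polytope of $\omega$, then $y^{2\alpha}$ has a nonzero coefficient in $\|\omega\|^2$. So the polytope lies in the segment from $(0,0,3)$ to $(2,1,0)$. This segment contains no other lattice point. Hence $\omega=\xi_1v_1+\xi_2v_2$ for constant vectors $v_1,v_2$.

Every monomial of $\langle A(y)\omega,\omega\rangle$ is therefore divisible by $y_3^6$ or by $y_1^2$. But $\tau=y_1y_2y_3^5$ is divisible by neither. $\square$

Let $(E_j)$ be a finite list of finite-dimensional spaces of real polynomials. Call a symmetric polynomial matrix $G$ *full over $(E_j)$* if it is a finite sum $\sum\mathbf g\mathbf g^T$, where the columns $\mathbf g$ span $\bigoplus_j E_j$. Equivalently, $G_{jl}=\mathbf e_j^TS_{jl}\mathbf e_l$, where $\mathbf e_j$ lists a basis of $E_j$ and the Gram matrix $S$ is positive definite.

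Write $E_jE_l$ for the span of products. We use three facts.

**(F1)** If $G$ is full, and $G'$ is symmetric with $G'_{jl}\in E_jE_l$, then $G+\delta G'$ is full for small $\delta$.

**(F2)** If $G_1,G_2$ are full, and the entries of $C$ lie in the corresponding product spaces, then $\left(\begin{smallmatrix}MG_1&C\\C^T&G_2\end{smallmatrix}\right)$ is full for large $M$.

**(F3)** If a real matrix $(\gamma_{jl})_{j,l=0}^n$ is positive definite and vanishes for odd $j+l$, then $(\gamma_{jl}r^{j+l})$ is full over $(\mathcal R_j)$.

The first two are immediate from Gram matrices. For (F3), take $\varepsilon>0$ small and write $\gamma-\varepsilon I$ as a sum of matrices $cc^T$, with each $c$ supported on indices of one parity. For even parity, use the column $(c_jr^j)_j$. For odd parity, use the three columns $(c_jr^{j-1}y_i)_j$. What remains is $\operatorname{diag}(\varepsilon r^{2j})$, and $r^{2j}$ is a positive combination of the squares of all monomials of degree $j$.

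**Lemma 10.** *There are $M,\delta>0$ such that $H=(m_{j+l})_{j,l=0}^8$ is pointwise positive semidefinite for all $\kappa\ge0$, and full over $(\mathcal R_j)_{j=0}^8$ for all $\kappa>0$.*

*Proof.* First let $\kappa=0$. Put $\pi_j=t^j$ for $j\le2$, and $\pi_j=t^{j-3}p$ for $3\le j\le8$. Define numbers $\hat\pi_j(\nu)$ by $\pi_j(\nu r,y)=r^j\hat\pi_j(\nu)$. Then
$$G_{jl}:=\ell(\pi_j\pi_l)=M\chi_{jl}r^{j+l}+a_{jl}\,\sigma r^{j+l-6}+\delta b_{jl}\,\tau r^{j+l-7},$$
where $a_{jl}=\sum_\nu a_\nu\hat\pi_j(\nu)\hat\pi_l(\nu)$, and $\chi_{jl},b_{jl}$ are defined in the same way. These coefficients have the following properties.

* $\chi_{jl}=0$ unless $j,l\le2$ and $j+l$ is even. The matrix $(\chi_{jl})_{j,l\le2}$ is positive definite.
* $a_{jl}=0$ unless $j+l$ is even and at least $6$. The matrix $(a_{jl})_{j,l\ge3}$ is positive definite, because $a_\nu>0$ at each of the six nodes where $\hat\pi_3\ne0$.
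* $b_{jl}=0$ unless $j+l$ is odd and at least $7$.

Put $E_j=\mathcal R_j$ for $j\le2$. For $j\ge3$, with $\mathcal R_{-1}=0$, put
$$E_j'=\xi_1\mathcal R_{j-3}+\xi_2\mathcal R_{j-3},\qquad E_j=E_j'+\eta\mathcal R_{j-4}.$$

*The block $j,l\ge3$.* Write $(a_{jl})=a'+\varepsilon I$ with $\varepsilon>0$ and $a'$ positive definite. By (F3), $(a'_{jl}\sigma r^{j+l-6})$ is full over $(E_j')$. The identity
$$(y_2\xi_1)^2+(y_3\xi_2)^2=(y_2\xi_1-y_3\xi_2)^2+2\eta^2$$
shows that, for $j\ge4$, the form $\sigma r^{2j-6}$ equals $2\eta^2r^{2j-8}$ plus a sum of squares from $E_j'$. Hence $(a_{jl}\sigma r^{j+l-6})$ is full over $(E_j)$.

If $b_{jl}\ne0$ in this block, one index, say $l$, is at least $4$. Then
$$\tau r^{j+l-7}\in(\xi_1\mathcal R_{j-3})(\eta\mathcal R_{l-4})\subset E_jE_l.$$
By (F1), we can fix $\delta>0$ so that this block of $G$ is full. The block does not involve $M$.

*The other blocks.* For $j\le2<l$, the entry $G_{jl}$ is independent of $M$. It is a form of degree $j+l$ in the ideal $(\xi_1,\xi_2)$, so it lies in $E_jE_l'$. The block $j,l\le2$ is $M$ times a full matrix, by (F3). By (F2), we can fix $M$ so that $G$ is full over $(E_j)$.

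Each $t^j$ is a combination of the $\pi_l$, $l\le j$, with coefficients in $\mathcal R_{j-l}$. So for $\kappa=0$ we obtain $H=\sum\mathbf g\mathbf g^T$ with $\mathbf g\in\bigoplus_j\mathcal R_j$. For $\kappa>0$, we add to this the matrix $\bigl(\kappa r^{j+l}\sum_\nu\nu^{j+l}\bigr)$, which is full by (F3). $\square$

Fix these $M$ and $\delta$. For $y\ne0$ the nine nodes $\nu r$ are distinct, so $H(y)\ge0$ forces $w_\nu(y)\ge0$ for all $\nu$. Also $m_0=3M+9\kappa>0$ and $h_\kappa(t,0)=m_0/t$. Hence $h_\kappa>0$ on $\Gamma$ for all $\kappa\ge0$.

The next lemma adapts Kummer's construction of pencils from Bézoutians [Ku].

**Lemma 11.** *For $\kappa>0$ there are real symmetric matrices $A_1,A_2,A_3$ and a vector $v$ with $h_\kappa(t,y)=\langle(t-A(y))^{-1}v,v\rangle$.*

*Proof.* Factor a positive definite Gram matrix of $H$. This gives forms $u_0,\dots,u_8$ of degrees $0,\dots,8$, with values in a real Euclidean space, such that
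$$\langle u_j(y),u_l(y)\rangle=m_{j+l}(y).$$
The coefficient vectors of these forms together make up a basis of that space.

Write $q=t^9+\sum_{j\le8}q_j(y)t^j$, and put $u_9=-\sum_{j\le8}q_ju_j$. Since $\ell(t^lq)=0$, we also have $\langle u_9(y),u_l(y)\rangle=m_{9+l}(y)$ for $l\le8$.

For $j,l\le8$, we seek a triple $\mathbf a_{jl}(y,z)$ of forms of bidegree $(j,l)$ with
$$y\cdot\mathbf a_{jl}=\langle u_{j+1}(y),u_l(z)\rangle,\qquad z\cdot\mathbf a_{jl}=\langle u_j(y),u_{l+1}(z)\rangle.\tag{14}$$
The first equation has a solution, since its right side has positive degree in $y$. For any such solution, the error in the second equation has bidegree $(j,l+1)$. It vanishes on $y=z$, because both right sides equal $m_{j+l+1}$ there.

Modulo the minors $y_iz_{i'}-y_{i'}z_i$, two monomials $y^\alpha z^\beta$ with the same bidegree and the same $\alpha+\beta$ are congruent. So the error has the form
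$$\sum_{i<i'}c_{ii'}(y_iz_{i'}-y_{i'}z_i),$$
with $c_{ii'}$ of bidegree $(j-1,l)$, and it is zero if $j=0$. Let $\epsilon_i$ denote the coordinate vectors of $\mathbb R^3$. Correcting $\mathbf a_{jl}$ by $\sum_{i<i'} c_{ii'}(y_i\epsilon_{i'}-y_{i'}\epsilon_i)$ removes the error and preserves the first equation. This solves (14).

By the basis property, there are unique matrices $A_i$ with
$$\langle A_iu_j(y),u_l(z)\rangle=(\mathbf a_{jl})_i\qquad(j,l\le8).$$
By (14), both $A(y)$ and $A(y)^T$ send $u_j(y)$ to $u_{j+1}(y)$ for $j\le8$. We may therefore replace each $A_i$ by its symmetric part.

With $v=u_0$, we have $\langle A(y)^jv,v\rangle=m_j$ for $j\le8$, and $q(A(y),y)v=0$. Both sequences $\langle A(y)^jv,v\rangle$ and $m_j$ satisfy the recurrence given by $q$, so they agree for all $j$. Summing the geometric series proves the lemma. $\square$

### 5.3. Proof of Theorem 2

Let $n_0,\dots,n_3\in\mathbb R^3$ be the unit vertices of a regular tetrahedron centred at $0$. For $0<\varepsilon\le1/20$, the vectors $(1/4,\varepsilon n_i)$ form a basis $\mathcal B_\varepsilon\subset\Gamma$ with sum $(1,0)$.

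The basis $\mathcal B_{1/20}$ is not good for $h_0$. Otherwise $L(t,y)=t-A(y)$ for bounded self-adjoint $A_i$, and expanding $h_0$ for large $t$ would contradict Lemma 9. So the chart of this basis for $h_0$ is not monotone. A pointwise limit of monotone functions is monotone. Hence we can fix $\kappa>0$ such that $\mathcal B_{1/20}$ is not good for $h_\kappa$.

For this $\kappa$, the pencil of Lemma 11 is positive definite near $(1/4,0)$. So $\mathcal B_\varepsilon$ is good for $h_\kappa$ when $\varepsilon$ is small.

By the Steinitz exchange lemma, there is a finite chain of bases from $\mathcal B_\varepsilon$ to $\mathcal B_{1/20}$, all contained in $\mathcal B_\varepsilon\cup\mathcal B_{1/20}$, in which consecutive bases differ in one vector. Somewhere in this chain, after reordering, a good basis $(e_0',e_1,e_2,e_3)$ is followed by a basis $(e_0,e_1,e_2,e_3)$ that is not good. Put
$$g(s)=1/h_\kappa(e_0+s_1e_1+s_2e_2+s_3e_3).$$

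This function is rational, positive and analytic on $(0,\infty)^3$. By Lemma 8, it is locally monotone and continues to a Pick–Agler function. By Lemma 7, it is not monotone on commuting triples. For $k>3$, let $g$ be independent of the remaining variables. $\square$

*Proof of Corollary 3.* In two variables, necessity is Theorem 1 for Type I. Sufficiency is Theorem 1 for Type II, followed by Lemma 7. For $k\ge3$, take $g$ from Theorem 2. Any free extension agrees with $g$ on commuting tuples, so it cannot be monotone. $\square$
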